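# Hyperbolic groups with an unsolvable embedding problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** By work of Sela and of Dahmani–Guirardel, one can decide whether two hyperbolic groups are isomorphic. We prove that one cannot decide whether the first embeds in the second, even if they are torsion-free, one-ended, and given as subgroups of index 3 and 4 in a common hyperbolic group. Along the way, we find a free subgroup of a hyperbolic group with unsolvable membership problem.

## 1. Introduction

Few classes of infinite groups are as well behaved algorithmically as the hyperbolic groups of Gromov [Gro]. Their word and conjugacy problems are solvable, and so is their isomorphism problem [Se1, DG]. Their subgroups are harder to control. Rips [Rip] found finitely generated subgroups with unsolvable membership problem, and further undecidability results followed [BMS, GW]. These arguments rest on a normal subgroup that is not finitely presented, so they do not describe how one hyperbolic group can sit inside another.

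The *embedding problem* asks for an algorithm that decides, from finite presentations of two groups, whether the first is isomorphic to a subgroup of the second. Torsion-free one-ended hyperbolic groups are coHopfian [Se2]. Two of them therefore embed in each other exactly when they are isomorphic, and this can be decided. To our knowledge, the one-sided question has remained open. We answer it.

**Theorem 1.1.** *The embedding problem for torsion-free one-ended hyperbolic groups is unsolvable. It remains unsolvable under either of the following restrictions.*

1. *The first group is a certain fixed group $P$.*
2. *The two groups are given as subgroups of index 3 and 4, respectively, in a torsion-free one-ended hyperbolic group.*

Isomorphic finite-index subgroups of a non-elementary hyperbolic group have the same index [Laz]. So in (2), any embedding carries a finite-index subgroup of the ambient group onto an infinite-index subgroup. Stark and Woodhouse [SW] discovered that this can happen in a one-ended hyperbolic group. They glue three surfaces along a circle, cut each surface of a 3-fold cover in two, and read one of the two parts as a cover of a *different* surface. This places the 3-fold cover inside a 4-fold cover.

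We use their construction in Section 2, with a group attached to each surface. Reading a part differently now requires a homomorphism between two of the attached groups, and we arrange that its injectivity is undecidable. The homomorphism comes from the next theorem, which is proved by small cancellation and also yields (1).

**Theorem 1.2.** *There exist a torsion-free finitely presented $C'(1/6)$ group $\Gamma$, a free subgroup $N=\langle h_1,h_2\rangle$ of rank two, a non-recursive set $\mathcal H\subset\mathbb N$, and computable sequences of words $w_n,v_n$ with the following properties.*

1. *If $n\in\mathcal H$, then $w_n\in N$ and $\langle N,v_n\rangle$ is not free.*
2. *If $n\notin\mathcal H$, then each of the triples $(h_1,h_2,w_n)$ and $(h_1,h_2,v_n)$ freely generates a free group.*

### Consequences for subgroups

The membership problem for $N$ in $\Gamma$ is unsolvable. Since $\Gamma$ has solvable word problem, no recursive function bounds the distortion of $N$. The largest distortion previously known to us for a hyperbolic subgroup of a hyperbolic group is Ackermannian [BDR]; see also [BBD]. Kazachkov [Kaz] recently found free subgroups with unsolvable membership problem in certain right-angled Artin groups. Those ambient groups contain $\mathbb Z^2$.

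No algorithm computes presentations of finitely presentable subgroups of $\Gamma$ from their generators, since it would compute the rank of $\langle N,w_n\rangle$. Bridson and Wilton [BW] proved such a statement for direct products of hyperbolic groups. Finally, no algorithm decides whether a 3-generator subgroup of $\Gamma$ is free. As $\Gamma$ embeds in some $\mathrm{GL}_d(\mathbb Z)$ [Wis, Ago, HW], the same holds for integer matrices. We claim novelty only for the statements about hyperbolic groups.

### Origin of the methods

Apart from the construction of [SW], we borrow four ideas. Padding relators with long words is due to Rips [Rip]. Running a recursion in the coset graph of a free subgroup is modelled on the hydra of [BDR]. Making a computation injective by recording its history is the method of Lecerf and Bennett [Ben]. Our test for $\pi_1$-injectivity is a form of the "no missing shells" criterion; compare [MW].

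### 1.1. Summary

The table places the results among related problems for torsion-free hyperbolic groups.

| Problem | Status |
|---|---|
| Isomorphism | Solvable [Se1, DG] |
| Mutual embedding of one-ended groups | Solvable [Se2, DG] |
| Embedding, with fixed source | Unsolvable: Theorem 1.1(1) |
| Embedding, for commensurable groups | Unsolvable: Theorem 1.1(2) |
| Membership in a free subgroup | Unsolvable: Theorem 1.2 |
| Embedding, with fixed target | Not settled here |
| Embedding of a closed surface group | Not settled here |

Section 2 deduces Theorem 1.1 from Proposition 2.1. Section 3 proves Theorem 1.2, and Section 4 uses it to prove Proposition 2.1.

## 2. The main example

We use two standard facts. First, if $A$ and $B$ are hyperbolic and $C$ is quasiconvex in both and malnormal in one, then $A*_CB$ is hyperbolic [BF, KM]. We call this the *combination theorem*. Second, roots are unique in a torsion-free hyperbolic group, because centralizers of nontrivial elements are cyclic.

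The next proposition supplies the groups to be attached. The set $\mathcal H$ is the one in Theorem 1.2.

**Proposition 2.1.** *There are torsion-free one-ended hyperbolic groups $\Lambda$, $P$ and $Q_n$, with $\Lambda\le P$ and $\Lambda\le Q_n$, and homomorphisms $f_n:P\to Q_n$ that restrict to the identity on $\Lambda$, such that the following hold.*

1. *Presentations of the $Q_n$, containing a fixed presentation of $\Lambda$, are computable from $n$.*
2. *The map $f_n$ is injective if and only if $n\notin\mathcal H$.*
3. *The group $P$ is generated by $\Lambda$ and fourth roots of elements of $\Lambda$. Some index-two subgroup of $P$ contains $\Lambda$.*
4. *Each of $P$ and $Q_n$ is an amalgam, over a free group, of $\Lambda$ and a group of cohomological dimension at most two.*
5. *Suppose $G$ is the fundamental group of a graph of groups in which the edge groups are free, and each vertex group is a copy of $\Lambda$ or has cohomological dimension at most two. Then every injective homomorphism $\Lambda\to G$ is conjugate to the inclusion of one of these copies.*

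By (3) and uniqueness of roots:

$$\text{two homomorphisms from $P$ to a torsion-free hyperbolic group that agree on $\Lambda$ are equal.}\tag{$*$}$$

*Proof of Theorem 1.1.* By Proposition 2.1(4), (5) and $(*)$, every embedding $P\to Q_n$ is conjugate to $f_n$. So $P$ embeds in $Q_n$ if and only if $n\notin\mathcal H$. This proves part (1).

For part (2), fix $n$. We build a space $X$ and covers $X_1$ and $X_2$ of degrees 3 and 4.

**The space $X$.** Fix a nontrivial element $c\in\Lambda$, and include it among the generators of $\Lambda$. Let $Z_0$ be a presentation complex for $P$, and let $Z_1,Z_2$ be two copies of one for $Q_n$. Each contains a loop $c$.

Let $\Sigma$ be an oriented surface of genus one with two boundary circles $\partial_0,\partial_1$, which carry the boundary orientation. Take three copies $\Sigma_0,\Sigma_1,\Sigma_2$, and set
$$\epsilon_0=1,\qquad \epsilon_1=-1,\qquad \epsilon_2=1.$$
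The *page* $B_i$ is obtained by gluing the circle $\partial_1$ of $\Sigma_i$ to the loop $c^{\epsilon_i}$ in $Z_i$. Form $X$ by identifying the three circles $\partial_0$ with one oriented circle $\gamma$, preserving orientations. Put $G=\pi_1(X)$.

**Claim 2.2.** *The group $G$ is torsion-free, hyperbolic and one-ended.*

*Proof.* It is a tree of torsion-free groups, so it is torsion-free. The two boundary subgroups form a malnormal family in $\pi_1(\Sigma)$. Hence each $\pi_1(B_i)$ is hyperbolic by the combination theorem. A nontrivial power of $\gamma$ fixes only one vertex of the Bass–Serre tree of this amalgam, so $\langle\gamma\rangle$ is malnormal in $\pi_1(B_i)$. Two more applications of the combination theorem show that $G$ is hyperbolic.

Let $G$ act on a tree with trivial edge stabilizers. Each $\pi_1(Z_i)$ is one-ended and so fixes a vertex. The boundary circles of the compact surface $\Sigma_0\cup\Sigma_i$, for $i=1,2$, are therefore elliptic. A compact surface group has no free splitting relative to its boundary, so these two surface groups also fix vertices. A nontrivial element fixes at most one vertex, so all these vertices coincide. Thus $G$ is freely indecomposable, and it is one-ended by Stallings' theorem. ∎

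**Covers of the pages.** The group $\pi_1(\Sigma)$ is free on $\alpha,\beta,\partial_1$, with $\partial_0^{-1}=[\alpha,\beta]\partial_1$. We need two connected covers, both instances of [Neu, Lemma 3.2].

- The assignment $(\alpha,\beta,\partial_1)\mapsto((12),1,1)$ gives a double cover $\widehat\Sigma$. It has genus one and four boundary circles, each of degree one.
- The assignment $(\alpha,\beta,\partial_1)\mapsto((12),(23),1)$ gives a triple cover $\Sigma'$. It has genus two, one boundary circle over $\partial_0$, and three over $\partial_1$.

Let $\widehat Z_0\to Z_0$ be the connected double cover given by Proposition 2.1(3). For $i=1,2$, let $\widehat Z_i$ be two disjoint copies of $Z_i$. In each case, $c$ has two lifts of degree one. Gluing along the lifts of $c$, we obtain covers
$$\widehat B_i=\widehat\Sigma_i\cup\widehat Z_i,\qquad B_i'=\Sigma_i'\cup(\widehat Z_i\sqcup Z_i)$$
of $B_i$, of degrees 2 and 3. The first has two circles over $\gamma$, and the second has one.

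**The covers $X_1$ and $X_2$.** Glue $B_0',B_1',B_2'$ along their circles over $\gamma$. This gives a connected cover $X_1\to X$ of degree 3.

To build $X_2$, take four copies $\gamma_*,\gamma_0,\gamma_1,\gamma_2$ of $\gamma$, and attach:

- a copy of $\widehat B_i$ joining $\gamma_*$ to $\gamma_i$, for $i=0,1,2$;
- a second copy of $\widehat B_0$, joining $\gamma_1$ to $\gamma_2$;
- a copy of $B_1$ along each of $\gamma_0$ and $\gamma_2$;
- a copy of $B_2$ along each of $\gamma_0$ and $\gamma_1$.

Each of the four circles meets exactly one sheet over each page. So $X_2\to X$ is a connected cover of degree 4.

**Claim 2.3.** *If $n\notin\mathcal H$, then $\pi_1(X_1)$ embeds in $\pi_1(X_2)$.*

*Proof.* Set $j(0)=1$, $j(1)=2$ and $j(2)=1$, so that $\epsilon_{j(i)}=-\epsilon_i$. Let $X^\circ\subset X_2$ be the union of the three pieces $\widehat B_i$ that meet $\gamma_*$ and, for each $i$, the copy of $B_{j(i)}$ attached along $\gamma_i$. This is a subgraph of spaces of $X_2$, so it is $\pi_1$-injective.

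Consider the surface $S_i=\widehat\Sigma_i\cup_{\gamma_i}\Sigma_{j(i)}$ in $X^\circ$. Orient it as $\widehat\Sigma_i$; this reverses the orientation of $\Sigma_{j(i)}$. It has genus two and four boundary circles. One of them is $\gamma_*$. Since $\epsilon_{j(i)}=-\epsilon_i$, each of the other three runs once along a lift of $c^{\epsilon_i}$. The surface $\Sigma_i'\subset X_1$ has the same description, with the circle of $X_1$ over $\gamma$ in place of $\gamma_*$.

By the classification of surfaces, there are homeomorphisms $\Sigma_i'\to S_i$ that agree on this circle and respect the attaching maps. We choose them to match the boundary circles attached to $\widehat Z_i$, so they extend over $\widehat Z_i$. For $i=1,2$ they also extend over the remaining copy of $Z_i$, because $Z_1$ and $Z_2$ are copies of one complex.

Thus $X_1$ and $X^\circ$ are obtained from the same space by attaching $Z_0$ and $Z_1$, respectively, along the loop $c$. If $L$ is the fundamental group of that space, then
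$$\pi_1(X_1)=L*_{\langle c\rangle}P,\qquad \pi_1(X^\circ)=L*_{\langle c\rangle}Q_n.$$
The map $f_n$ is injective and fixes $c$. So the homomorphism given by the identity on $L$ and by $f_n$ on $P$ preserves reduced forms, and it is injective. ∎

**Claim 2.4.** *If $n\in\mathcal H$, then $\pi_1(X_1)$ does not embed in $\pi_1(X_2)$.*

*Proof.* The space $X_1$ contains a $\pi_1$-injective copy of $Z_0$. So it suffices to rule out an embedding $g:P\to\pi_1(X_2)\le G$.

Let $\iota_i:\pi_1(Z_i)\to G$ be the inclusions. By Proposition 2.1(4), the group $G$ has a splitting as in Proposition 2.1(5), with three copies of $\Lambda$. So a conjugate of $g$ agrees on $\Lambda$ with one of $\iota_0$, $\iota_1f_n$ and $\iota_2f_n$. By $(*)$, it equals that map. The last two maps are not injective, so $\pi_1(X_2)$ contains a conjugate of $\iota_0(P)$.

It follows that some component of the preimage of $Z_0$ in $X_2$ has degree one. But this preimage consists of two copies of the connected double cover $\widehat Z_0$. ∎

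Presentations of $G$, $\pi_1(X_1)$ and $\pi_1(X_2)$, together with the inclusions, are computable from $n$. By Claim 2.2, all three groups are torsion-free, hyperbolic and one-ended. By Claims 2.3 and 2.4, an algorithm for part (2) would decide membership in $\mathcal H$. ∎

## 3. Membership in a free subgroup is unsolvable

### Programs

A *program* consists of disjoint finite sets $T$ of *stack letters* and $A$ of *procedures*, together with *rules*
$$ta\to W\qquad(t\in T,\ a\in A,\ W\in(T\cup A)^*).$$
There is at most one rule for each pair $(t,a)$. Here a star denotes the set of positive words.

A *step* applies a rule to the first procedure in a word and the letter before it. If $x\in T^*$ and $xW$ reaches a word of $T^*$ after finitely many steps, we call that word $x\cdot W$. The number of steps is its *cost*. Otherwise, $x\cdot W$ is undefined. We have
$$x\cdot t=xt,\qquad x\cdot(W_1W_2)=(x\cdot W_1)\cdot W_2,\qquad (xt)\cdot a=x\cdot W\ \text{ for a rule } ta\to W.$$
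In each equation, one side is defined exactly when the other is. Costs add in the second equation. In the third, the left side costs one more than the right.

**Lemma 3.1.** *There are a program, a procedure $a_0$, and a computable sequence $x_n\in T^*$ such that:*

1. *the set $\mathcal H=\{n: x_n\cdot a_0\text{ is defined}\}$ is not recursive;*
2. *for each $a\in A$, the partial map $x\mapsto x\cdot a$ is injective and has nonempty domain.*

*Proof.* Take a deterministic Turing machine with a one-way infinite tape, blank symbol $\square$, initial state $q_0$ and halting state $q_h$. We assume it never moves left from its end marker $\triangleright$, and that it has an instruction whenever its state is not $q_h$. Start it on $\triangleright1^n$, with the head on the first blank. Choose the machine so that the set of $n$ for which it halts is not recursive.

The stack letters are the tape symbols $\sigma$ and the states $q$. The procedures are barred copies $\bar\sigma,\bar q$ of these, and one more symbol $a_0$. If the machine, in state $q$ reading $\sigma$, writes $\sigma'$ and enters $q'$, use the rule
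$$q\bar\sigma\to\sigma'q'\quad\text{for a right move},\qquad q\bar\sigma\to\bar q'\bar\sigma'\quad\text{for a left move}.$$
Add the rules
$$\sigma\bar q\to q\bar\sigma,\qquad qa_0\to q\,\overline{\square}\,a_0\quad(q\ne q_h),\qquad q_ha\to q_h\quad(a\in A).$$
A word $\sigma_1\cdots\sigma_i\,q\,\bar\sigma_{i+1}\cdots\bar\sigma_j\,a_0$ records a configuration with the head on cell $i+1$. The steps follow the machine, and if $q_h$ appears it erases all remaining procedures. So (1) holds with $x_n=\triangleright1^nq_0$.

We now modify the program. Add two new stack letters $\mathtt 0,\mathtt 1$, with rules $\mathtt 0a\to a$ and $\mathtt 1a\to a$ for all $a\in A$. Then append a *tag* in $\{\mathtt 0,\mathtt 1\}^*$ to the right side of every rule. The tags are distinct and have the same positive length.

Compare a word with the result of erasing its letters $\mathtt 0,\mathtt 1$. A step by an old rule performs the corresponding step on the erased word. A step by a new rule leaves the erased word unchanged and moves the first procedure one place to the left, so only finitely many such steps occur in a row. Hence (1) still holds. Also, $q_h\cdot a$ is defined for every $a$.

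Suppose $x\cdot a=y\cdot a$. We prove $x=y$ by induction on the cost of $x\cdot a$. The common value ends with the tag of the first rule applied, so this rule $ta\to W$ is the same on both sides. Thus $x=x't$, $y=y't$ and $x'\cdot W=y'\cdot W$. Now cancel the letters of $W$ one at a time from the right. Stack letters act injectively, and the procedures occurring in $x'\cdot W$ have smaller cost, so the inductive hypothesis applies to them. We obtain $x'=y'$. ∎

### The group

Fix the program of Lemma 3.1. The group $\Gamma$ has generators $T\cup A\cup\{h_1,h_2\}$. Call the letters of $T\cup A$ and their inverses *special*. The relators are
$$t\,h_i\,t^{-1}\,U^{-1}\qquad(t\in T,\ i=1,2)\tag{I}$$
and, for each rule $ta\to l_1\cdots l_j$,
$$t\,U\,a\,(U\,l_1\,U\,l_2\cdots U\,l_j\,U)^{-1}.\tag{II}$$
Every occurrence of $U$ stands for a different *padding word*. These are positive words in $h_1,h_2$ of a common length $\ell$, chosen as follows.

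Let $m$ be the number of padding words needed. Take a de Bruijn sequence of order $p$ in the two blocks $h_1h_1h_2$ and $h_1h_2h_2$, so that no string of $p$ blocks occurs twice. Cut from it $m$ disjoint segments of $\lfloor2^p/m\rfloor$ blocks each. The subword $h_2h_1$ occurs exactly at the boundaries between blocks. So a string of $3p+6$ letters occurs in at most one position among the padding words. No padding word contains $h_1^3$ or $h_2^3$.

Let $\mathcal R$ be the set of cyclic permutations of the relators and their inverses. In a relator, consecutive padding words are separated by at most three letters. Hence, for $d\le\ell$:

$$\text{a subword of length $2d+2$ of a word in $\mathcal R$ contains $d$ consecutive letters of one word $U^{\pm1}$.}\tag{$\dagger$}$$

Taking $d=3p+6$ shows that every piece has length less than $6p+14$, whereas $\ell$ grows exponentially with $p$.

Let $k$ be the greatest length of the right side of a rule, and put $\lambda=1/(24(k+2))$. Choose $p$ so large that $\ell>100$ and the presentation satisfies $C'(\lambda)$. No relator is a proper power. So $\Gamma$ is torsion-free and hyperbolic, and it has cohomological dimension at most two [LS].

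Every $r\in\mathcal R$ satisfies $\ell\le|r|\le(k+2)(\ell+1)$, so $3\lambda|r|\le\ell/4$. Greendlinger's lemma [LS, Theorem V.4.4] therefore gives:

$$\text{a nonempty reduced word equal to $1$ in $\Gamma$ contains a subword $s$ of some $r\in\mathcal R$ with $|s|>|r|-\ell/4$.}\tag{G}$$

Put $N=\langle h_1,h_2\rangle$, fix a stack letter $t_0$, and define
$$w_n=(x_na_0)\,h_1\,(x_na_0)^{-1},\qquad v_n=(x_na_0)\,t_0\,(x_na_0)^{-1}.$$

### The complex of computations

Let $Y$ be the following labelled 2-complex. Its vertex set is $T^*$, and its base point is the empty word. At each vertex $x$, there are:

- loops labelled $h_1$ and $h_2$;
- an edge labelled $t$ from $x$ to $xt$, for each $t\in T$;
- an edge labelled $a$ from $x$ to $x\cdot a$, for each $a\in A$ such that $x\cdot a$ is defined.

By Lemma 3.1(2), this graph is *folded*: a word can be read along at most one path from a given vertex.

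Each relator (I) can be read along a closed path at every vertex $x$. The relator (II) of a rule $ta\to W$ can be read along a closed path at $x$ whenever $x\cdot W$ is defined. Attach a 2-cell along each of these paths. Reading labels defines a homomorphism $\pi_1(Y)\to\Gamma$.

**Lemma 3.2.** *The group $\pi_1(Y)$ is free on the two loops at the base point.*

*Proof.* The edges labelled by $T$ form a spanning tree. The remaining edges generate $\pi_1(Y)$, subject to one relation for each 2-cell.

The cell (I) at $x$ expresses the loop $h_i$ at $xt$ in terms of the loops at $x$. The cell (II) at $x$ expresses the edge $a$ leaving $xt$ in terms of the loops labelled $h_1,h_2$ and procedure edges of smaller cost. Every generator other than the two base loops is expressed in this way by exactly one cell. These dependencies are well founded, so the generators can be eliminated along with their cells. ∎

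**Lemma 3.3.** *Let $s$ be a subword of $r\in\mathcal R$ with $|s|>|r|-\ell$. Every path in $Y$ labelled $s$ runs along the boundary of a 2-cell labelled by $r$.*

*Proof.* After inverting, assume that $r$ is a cyclic permutation of (I) or (II). Since $Y$ is folded, it suffices to find a cell whose boundary shares one edge with the path, in the same position of $r$.

In case (I), the word $s$ has at least four letters, so it contains a letter of $U^{-1}$. This letter is read at some vertex $x$, and we use the cell at $x$.

In case (II), let the rule be $ta\to W$. The part of $r$ outside $s$ is shorter than a padding word, so it contains at most one special letter. By shortening $s$, we may assume it contains exactly one. The letters $h_1,h_2$ label loops, so we may ignore them. We are left with a path that reads the cyclic word $taW^{-1}$ with one letter omitted.

If the omitted letter is the displayed $t$ or $a$, then the path contains a subpath reading $W^{-1}$ and ending at some vertex $x$. Hence $x\cdot W$ is defined. Otherwise, the path contains a subpath reading $ta$ from some vertex $x$. Then $(xt)\cdot a$ is defined, and so $x\cdot W$ is defined. In both cases, we use the cell (II) at $x$. ∎

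*Proof of Theorem 1.2.* Suppose first that $n\notin\mathcal H$, so no edge labelled $a_0$ leaves $x_n$. Let $\zeta$ be $h_1$ or $t_0$. Form $Y'$ from $Y$ by adding a new vertex, an edge labelled $a_0$ from $x_n$ to it, and a loop labelled $\zeta$ at it. The complex $Y'$ is folded. By Lemma 3.2, $\pi_1(Y')$ is free of rank three, with a basis that maps to
$$h_1,\qquad h_2,\qquad (x_na_0)\,\zeta\,(x_na_0)^{-1}.$$

**Claim 3.4.** *The homomorphism $\pi_1(Y')\to\Gamma$ is injective.*

*Proof.* Suppose not, and take a shortest edge path representing a nontrivial element of the kernel. Its label is reduced, since $Y'$ is folded. So the label contains a subword $s$ as in (G). Consider the subpath labelled $s$.

No word of $\mathcal R$ contains $a_0\zeta^ja_0^{-1}$ or $\zeta^{\pm3}$. So the two new edges can occur only among the first three and last three edges of this subpath. Delete those six edges. What remains lies in $Y$ and has length greater than $|r|-\ell/4-6>|r|-\ell$.

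By Lemma 3.3, it runs along the boundary of a 2-cell. Since $Y'$ is folded, so does the whole subpath labelled $s$. As $|s|>|r|/2$, pushing this subpath across the cell shortens the original path, a contradiction. ∎

This proves (2). Since some $n$ lies outside $\mathcal H$, it also shows that $N$ is free of rank two. By Lemma 3.2, the label of every closed path in $Y$ at the base point lies in $N$.

Now suppose $n\in\mathcal H$, and put $g=x_na_0\in\Gamma$. The word $x_na_0$ labels a path in $Y$ from the base point, and there are loops $h_1,h_2$ at its endpoint. Hence $gNg^{-1}\le N$. In particular, $w_n\in N$.

Moreover, $\langle N,v_n\rangle$ contains $g\langle N,t_0\rangle g^{-1}$. By (I), the group $t_0Nt_0^{-1}$ is generated by two padding words. It is a proper subgroup of $N$, because these words have length divisible by 3. In a free group, no finitely generated subgroup is conjugate to a proper subgroup of itself. So $\langle N,t_0\rangle$ is not free, and neither is $\langle N,v_n\rangle$. ∎

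## 4. The attached groups

Although $N$ is badly distorted, fourth powers of our three elements always generate an undistorted subgroup.

**Lemma 4.1.** *For every $n$, the elements $h_1^4,h_2^4,w_n^4$ freely generate a quasiconvex subgroup of $\Gamma$.*

*Proof.* Let $\Delta$ be the finite folded graph built as follows. At a base vertex, attach cycles labelled $h_1^4$ and $h_2^4$, and an arc labelled $x_na_0$. At the far end of the arc, attach a cycle labelled $h_1^4$. It suffices to show that the label $u$ of every reduced path in $\Delta$ is a geodesic word in $\Gamma$.

Only the base vertex meets edges labelled by both $h_1$ and $h_2$. So if $u^{\pm1}$ contains $h_2h_1^jh_2$ or $h_1h_2^jh_1$, then $4$ divides $j$. Any five consecutive letters of a padding word contain such a subword with $j\in\{1,2\}$. By $(\dagger)$, a common subword of $u$ and a word of $\mathcal R$ has length at most 11.

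Let $u'$ be a geodesic word representing the same element as $u$, and suppose $u'\ne u$. Apply (G) to the free reduction of $u(u')^{-1}$. At most 11 letters of the resulting subword $s$ come from $u$. So $(u')^{-1}$ contains a subword of $r$ of length greater than $|r|-\ell/4-11>|r|/2$. This is impossible for a geodesic word. ∎

*Proof of Proposition 2.1.* By Kojima [Koj], there is a closed hyperbolic 3-manifold $M$ with trivial isometry group. Put $\Lambda=\pi_1(M)$.

Every non-elementary torsion-free hyperbolic group contains malnormal quasiconvex free subgroups of every finite rank [Kap; DGO, Theorem 2.24]. Choose such a subgroup $E\le\Lambda$ with basis $e_1,e_2,e_3$. Let $F$ be free on $z_1,z_2,z_3$, and define
$$P=\langle\Lambda,F\mid e_1=z_1^4,\ e_2=z_2^4,\ e_3=z_3^4\rangle,$$
$$Q_n=\langle\Lambda,\Gamma\mid e_1=h_1^4,\ e_2=h_2^4,\ e_3=w_n^4\rangle.$$
Both groups are amalgams over $E$; for $Q_n$, this uses Lemma 4.1. They are torsion-free, and they are hyperbolic by the combination theorem. Properties (1) and (4) are immediate. For (3), map $P$ onto $\mathbb Z/2$ by sending $z_1$ to $1$, and $\Lambda,z_2,z_3$ to $0$.

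Let $f_n$ be the identity on $\Lambda$, and send $z_1,z_2,z_3$ to $h_1,h_2,w_n$. If $n\in\mathcal H$, then $f_n(F)=N$ is free of rank two, so $f_n$ is not injective. If $n\notin\mathcal H$, then $f_n$ is injective on $F$ by Theorem 1.2. It also maps $E$ onto $E$, so it maps $F\setminus E$ into $\Gamma\setminus E$. Thus it preserves reduced forms and is injective. This proves (2).

**Claim 4.2.** *The groups $P$ and $Q_n$ are one-ended.*

*Proof.* Let either group act on a tree with trivial edge stabilizers. The one-ended group $\Lambda$ fixes a vertex; let $S$ be the stabilizer of that vertex. A nontrivial element fixes at most one vertex, so $S$ is malnormal. In particular, $S$ contains all roots of its nontrivial elements. For $P$, this gives $S=P$.

For $Q_n$, it gives $N\le S$. By (I) and malnormality, $T\subset S$. For $a\in A$, choose $x\in T^*$ such that $x\cdot a$ is defined. Then $(xa)h_1(xa)^{-1}$ labels a closed path in $Y$, so it lies in $N$. Hence $xa\in S$, and so $a\in S$. Thus $S=Q_n$. Both groups are freely indecomposable, and Stallings' theorem applies. ∎

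It remains to prove (5). An embedding $\Lambda\to G$ gives an action of $\Lambda$ on the Bass–Serre tree of $G$, with free edge stabilizers. If every vertex stabilizer had cohomological dimension at most two, then so would $\Lambda$, by the Mayer–Vietoris sequence. But $\Lambda$ has dimension three, and its infinite-index subgroups have dimension at most two [Str]. So some vertex stabilizer has finite index in $\Lambda$. Then $\Lambda$ has a finite orbit, and therefore fixes a vertex.

The corresponding vertex group of $G$ has dimension at least three, so it is a conjugate of one of the copies of $\Lambda$. After conjugating, our embedding is an injective endomorphism of $\Lambda$. Its image has finite index, again by dimension. By Mostow rigidity, the corresponding cover of $M$ is isometric to $M$, and comparing volumes shows that the index is one. The endomorphism is thus an automorphism induced by an isometry of $M$, so it is inner. ∎

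## References

[Ago] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).

[BBD] J. Barnard, N. Brady and P. Dani, *Super-exponential distortion of subgroups of CAT(−1) groups*, Algebr. Geom. Topol. 7 (2007).

[BMS] G. Baumslag, C. F. Miller III and H. Short, *Unsolvable problems about small cancellation and word hyperbolic groups*, Bull. London Math. Soc. 26 (1994).

[Ben] C. H. Bennett, *Logical reversibility of computation*, IBM J. Res. Develop. 17 (1973).

[BF] M. Bestvina and M. Feighn, *A combination theorem for negatively curved groups*, J. Differential Geom. 35 (1992).

[BDR] N. Brady, W. Dison and T. Riley, *Hyperbolic hydra*, Groups Geom. Dyn. 7 (2013).

[BW] M. R. Bridson and H. Wilton, *On the difficulty of presenting finitely presentable groups*, Groups Geom. Dyn. 5 (2011).

[DG] F. Dahmani and V. Guirardel, *The isomorphism problem for all hyperbolic groups*, Geom. Funct. Anal. 21 (2011).

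[DGO] F. Dahmani, V. Guirardel and D. Osin, *Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces*, Mem. Amer. Math. Soc. 245 (2017).

[Gro] M. Gromov, *Hyperbolic groups*, in Essays in Group Theory, Springer, 1987.

[GW] D. Groves and H. Wilton, *Immutability is not uniformly decidable in hyperbolic groups*, arXiv:1703.05725.

[HW] F. Haglund and D. T. Wise, *Special cube complexes*, Geom. Funct. Anal. 17 (2008).

[Kap] I. Kapovich, *A non-quasiconvexity embedding theorem for hyperbolic groups*, Math. Proc. Cambridge Philos. Soc. 127 (1999).

[Kaz] I. Kazachkov, *The membership problem for right-angled Artin groups and mapping class groups*, arXiv:2611.37215.

[KM] O. Kharlampovich and A. Myasnikov, *Hyperbolic groups and free constructions*, Trans. Amer. Math. Soc. 350 (1998).

[Koj] S. Kojima, *Isometry transformations of hyperbolic 3-manifolds*, Topology Appl. 29 (1988).

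[Laz] N. Lazarovich, *Finite index rigidity of hyperbolic groups*, arXiv:2302.04484.

[LS] R. C. Lyndon and P. E. Schupp, *Combinatorial Group Theory*, Springer, 1977.

[MW] J. McCammond and D. T. Wise, *Coherence, local quasiconvexity, and the perimeter of 2-complexes*, Geom. Funct. Anal. 15 (2005).

[Neu] W. D. Neumann, *Immersed and virtually embedded $\pi_1$-injective surfaces in graph-manifolds*, Algebr. Geom. Topol. 1 (2001).

[Rip] E. Rips, *Subgroups of small cancellation groups*, Bull. London Math. Soc. 14 (1982).

[Se1] Z. Sela, *The isomorphism problem for hyperbolic groups I*, Ann. of Math. 141 (1995).

[Se2] Z. Sela, *Structure and rigidity in (Gromov) hyperbolic groups and discrete groups in rank 1 Lie groups II*, Geom. Funct. Anal. 7 (1997).

[SW] E. Stark and D. Woodhouse, *Hyperbolic groups that are not commensurably coHopfian*, arXiv:1812.07799.

[Str] R. Strebel, *A remark on subgroups of infinite index in Poincaré duality groups*, Comment. Math. Helv. 52 (1977).

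[Wis] D. T. Wise, *Cubulating small cancellation groups*, Geom. Funct. Anal. 14 (2004).
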